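\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,dsfont,esint,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\1}{\mathds 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\ee}{\mathfrak e}
\newcommand{\gap}{\mathfrak g}
\newcommand{\bi}{\mathbf i}
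\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}
\allowdisplaybreaks

\title[A sharp Poincar\'e-type inequality for Bose gases]{A sharp Poincar\'e-type inequality for the excitation energy and the condensation of dilute Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the energy of a dilute Bose gas above its ground state controls the kinetic energy on every length scale well beyond the healing length, with the optimal constant one and uniformly in the volume. In particular, $H_{N,\kappa}-E_{N,\kappa}\ge \gap\,\cN_+-o(N)$ in the whole range $0<\kappa<2/3$, where $\gap$ is the spectral gap of the free Laplacian. We also show that the excitation energy per particle $\Gamma$-converges to the Dirichlet energy of maps into the circle.
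\end{abstract}

\subjclass[2020]{Primary 81V70; Secondary 26D10, 82B10, 60K35.}
\keywords{Poincar\'e inequality, dilute Bose gases, Bose--Einstein condensation, Feynman--Kac formula, $\Gamma$-convergence}

\maketitle

\section{Introduction}

Let $-\Delta$ be the Neumann or the periodic Laplacian on $\Lambda_L=[0,L]^3$, and let $Q$ be the projection onto the functions of mean zero. The Poincar\'e inequality says that
\begin{equation}\label{eq:P}
-\Delta\ge \gap L^{-2}Q,
\end{equation}
where $\gap=\pi^2$ in the Neumann case and $\gap=4\pi^2$ in the periodic case. Summed over $N$ particles, it bounds the energy of an ideal Bose gas from below by $\gap L^{-2}\cN_+$, where $\cN_+=\sum_iQ_{x_i}$ counts the particles outside the condensate.

This paper concerns the analogue of \eqref{eq:P} for an interacting gas with Hamiltonian $H$ and ground state energy $E$, namely
\begin{equation}\label{eq:goal}
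H-E\ge \gap L^{-2}\big(\cN_+-o(N)\big).
\end{equation}
Such a bound gives Bose--Einstein condensation (BEC) for every state with excitation energy $o(N/L^2)$. Nothing better can hold, since on the torus a Galilean boost empties the constant mode at the cost $\gap N/L^2$.

Localization methods, such as the one of Chong, Liang and Nam \cite{CLN}, compare $H$ with an asymptotic formula for $E$. They reach boxes in which the error of that formula is smaller than $N/L^2$. We compare $H$ with the exact value of $E$. We write an arbitrary state as $G\Phi$, where $\Phi$ has a Feynman--Kac representation and the Dirichlet form of $G$ is bounded by the excitation energy. We then localize to long thin tubes instead of cubes. A Poincar\'e inequality shows that $G$ is almost constant as a function of a sparse set of particles in the tube, and these particles suffice to carry the phase from one end of the tube to the other.

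This yields \eqref{eq:goal} with no upper restriction on the volume, together with its analogue on all smaller scales that are large compared to the healing length. The precise statements follow.

\section{Main Results}

Throughout, $0\le V\in L^1(\mathbb R^3)$ is radial, compactly supported and not zero almost everywhere. Its scattering length is $\mathfrak a>0$. Let
\[
H_{N,L}=\sum_{i=1}^N-\Delta_{x_i}+\sum_{1\le i<j\le N}V(x_i-x_j)
\]
act on the bosonic space $L^2_s(\Lambda_L^N)$, with Neumann or periodic boundary conditions. In the periodic case distances are measured on the torus. We write $E_{N,L}$ for the ground state energy and $\rho=N/L^3$ for the density.

\subsection{A Poincar\'e-type inequality for the excitation energy}

\begin{theorem}[Sharp kinetic inequality]\label{thm:kin}
For every $\eps>0$ there is $\delta_0>0$, depending only on $\eps$ and $V$, such that
\begin{equation}\label{eq:kin}
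H_{N,L}-E_{N,L}\ \ge\ \sum_{i=1}^N\min\{-\Delta_{x_i},\mu\}-\eps\mu N
\end{equation}
as quadratic forms on $L^2_s(\Lambda_L^N)$, whenever $\rho\le\delta_0$ and $L^{-2}\le\mu\le\delta_0\rho$.
\end{theorem}

\begin{remark}
For $\mu=\gap L^{-2}$ the inequality reads $H_{N,L}-E_{N,L}\ge\gap L^{-2}(\cN_+-\eps N)$. There is no upper bound on $L$, so the thermodynamic limit at a fixed small density is included. Larger values of $\mu$ give information on states of larger, even extensive, excitation energy.
\end{remark}

\begin{remark}
The factor one in front of the sum is optimal on every scale. On the torus, multiply the ground state by $\prod_je^{ik\cdot x_j}$ and take $\mu=|k|^2$. The energy rises by exactly $\mu N$. By \eqref{eq:kin} for the ground state, the sum then has expectation $(1-o(1))\mu N$ as $\rho\to0$ and $\mu/\rho\to0$.
\end{remark}

\subsection{Condensation beyond the Gross--Pitaevskii regime}

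Let $\Lambda=[0,1]^3$. As in \cite{CLN}, consider on $L^2_s(\Lambda^N)$ the operator
\[
H_{N,\kappa}=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}N^{2-2\kappa}V\big(N^{1-\kappa}(x_i-x_j)\big)
\]
with ground state energy $E_{N,\kappa}$. It is unitarily equivalent to $L^2H_{N,L}$ with $L=N^{1-\kappa}$, so that $\rho=N^{3\kappa-2}$ and $\rho L^2=N^\kappa$. The values $\kappa=0$ and $\kappa=2/3$ are the Gross--Pitaevskii (GP) and the thermodynamic scalings.

\begin{theorem}[Bose--Einstein condensation]\label{thm:BEC}
Let $\kappa\in(0,2/3)$. Then, as $N\to\infty$,
\begin{equation}\label{eq:BEC}
H_{N,\kappa}-E_{N,\kappa}\ge\gap\,\cN_+-o(N).
\end{equation}
In particular, normalized states with $\langle\Psi_N,H_{N,\kappa}\Psi_N\rangle\le E_{N,\kappa}+o(N)$ satisfy $\langle\Psi_N,\cN_+\Psi_N\rangle=o(N)$. The constant $\gap$ cannot be increased. For every $c>0$ there are normalized states of energy at most $E_{N,\kappa}+cN$ with $\liminf\langle\Psi_N,\cN_+\Psi_N\rangle/N>0$.
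\end{theorem}

At the threshold, where the excitation energy is of order $N$, we identify the limiting states and their energy. Let $\gamma^{(k)}_\Psi$ be the $k$-particle density matrix of $\Psi$, with trace one, rescaled to $\Lambda$. Let $H^1(\Lambda;\mathbb S^1)$ be the set of $u\in H^1(\Lambda)$ with $|u|=1$ almost everywhere, periodic in the periodic case. We identify functions that differ by a constant phase.

\begin{theorem}[Limit of the excitation energy]\label{thm:Gamma}
Let $\rho\to0$ and $\rho L^2\to\infty$, for instance $L=N^{1-\kappa}$ with $\kappa\in(0,2/3)$. Put $\ee(\Psi)=L^2N^{-1}\langle\Psi,(H_{N,L}-E_{N,L})\Psi\rangle$.
\begin{enumerate}[(i)]
\item If $\Psi_N$ are normalized and $\liminf\ee(\Psi_N)<\infty$, there are a subsequence and a probability measure $\mathsf m$ on $H^1(\Lambda;\mathbb S^1)$ such that, in trace norm and for all $k$,
\[
\gamma^{(k)}_{\Psi_N}\to\int\proj{u^{\otimes k}}\dd\mathsf m(u),\qquad\text{and}\qquad\int\|\nabla u\|_2^2\dd\mathsf m(u)\le\liminf\ee(\Psi_N).
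\]
\item For every $u\in H^1(\Lambda;\mathbb S^1)$ there are normalized $\Psi_N$ with $\gamma^{(1)}_{\Psi_N}\to\proj u$ and $\ee(\Psi_N)\to\|\nabla u\|_2^2$.
\end{enumerate}
\end{theorem}

\subsection{Remarks on previous results}

In the GP regime, BEC was proved by Lieb and Seiringer \cite{LS}, and with the optimal rate in \cite{BBCS}. For $\kappa>0$, condensation of low-energy states was obtained for $\kappa<1/43$ in \cite{ABS} and for $\kappa<2/5$ by Fournais \cite{F}. Chong, Liang and Nam \cite{CLN} gave a short proof for $\kappa<2/11$ and decreasing $V$, and reached $\kappa<2/7$ for bounded $V$. By the energy lower bounds in their proofs, the states they consider have energy $E_{N,\kappa}+o(N)$, so Theorem~\ref{thm:BEC} contains both results. Junge \cite{J} refined their localization and went slightly past $\kappa=2/5$.

Recent preprints of OpenAI establish BEC in the thermodynamic limit, for ground states \cite{O1,O2} and for Gibbs states at low temperature \cite{O2,O4}. Bogoliubov's depletion formula for ground states is proved in \cite{O3}. These are statements about exact equilibrium states. Theorems~\ref{thm:kin}--\ref{thm:Gamma} apply to arbitrary states and determine the exact energy cost of destroying condensation. For ground states they are weaker than \cite{O3}, since we obtain no rate for the error terms. We also do not treat hard cores.

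An essential part of our method comes from \cite{O1,O2}. There one freezes most Feynman--Kac trajectories, shifts the midpoints of the others along a random route that avoids bad cells, and bounds the second moment of the averaged likelihood. That argument builds on Peres and Sly \cite{PS} and on the unpredictable paths of \cite{BPP}. We prove the version we need in Section~\ref{sec:chains} and Appendix~\ref{app:paths}. Our additions are the representation of an arbitrary state in Lemma~\ref{lem:smooth}, the Poincar\'e and entropy estimates in tubes, and the telescoping argument that gives the sharp constant. The reduction to pure condensates by measuring a few particles follows an idea of Brand\~ao and Harrow \cite{BH}. Apart from standard tools, we quote only the leading order of the energy \cite{LY} and a lemma on lattice boundaries \cite{T}.

Section~\ref{sec:tubes} contains the estimate in tubes, and Section~\ref{sec:proofs} derives the theorems from it. Local density bounds are proved in Appendix~\ref{app:density}, and the random paths are constructed in Appendix~\ref{app:paths}.

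\section{Poincar\'e-type Inequality in Tubes}\label{sec:tubes}

We drop the indices on $H$ and $E$ and set $\xi=\rho^{-1/2}$, $T=\xi^2$. A sequence of triples $(N,L,\lambda)$ is \emph{admissible} if $\rho\to0$, $\lambda/\xi\to\infty$ and $L/\lambda\in\{1,2,4,\dots\}$. We divide $\Lambda_L$ into $J=(L/\lambda)^3$ cubes $\Omega$ of side $\lambda$, called \emph{windows}. If $J=1$ in the periodic case, the window is the torus. For normalized $\Psi$ let
\[
\ee(\Psi)=\lambda^2N^{-1}\langle\Psi,(H-E)\Psi\rangle .
\]
Set $\nabla_{d,h}f(x)=f(x+h\lambda\be_d)-f(x)$ if both points lie in the same window, and $\nabla_{d,h}f(x)=0$ otherwise. On wave functions it acts in the first variable.

In this section we fix $\ee_0$ and assume $\ee(\Psi)\le\ee_0$. Constants $C,c$ depend only on $V$ and $\ee_0$, while $C',c'$ may also depend on a small parameter $\eps$. Terms $o(1)$ vanish along the admissible sequence, uniformly in $\Psi$, when all other parameters are fixed.

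\begin{proposition}\label{prop:main}
For small $\eps>0$ there are numbers $D_1,D_2,D_3\ge0$, depending on $\Psi$ and $\eps$, with $\sum_dD_d\le\ee(\Psi)+C\eps+o(1)$, such that the following holds for every fixed $h\in(0,1/4]$.
\begin{enumerate}[(a)]
\item $\|\nabla_{d,h}\Psi\|^2\le C\sqrt\eps+C'h+o(1)$.
\item Fix $K\ge1$ and $k\in\mathbb N$. Let $u:\Lambda_L\to\mathbb S^1$ be constant on the dyadic cubes of side $2^{-k}\lambda$, let $\Theta_\Omega\in L^2_s(\Lambda_L^{N-1})$, and put $\eta=\|\Psi-\sum_\Omega(\1_\Omega u)\otimes\Theta_\Omega\|$. Then, uniformly in $u$ and $\Theta_\Omega$,
\[
\fint_{\Lambda_L}\min\{h^{-2}|\nabla_{d,h}u|^2,K\}\le D_d+C\sqrt\eps+C'Kh^2+C'h^{-2}\eta^2+o(1).
\]
\end{enumerate}
\end{proposition}

The proof uses the parameters
\begin{equation}\label{eq:order}
\eps,\quad R,\quad A,\quad R',\quad \delta,\quad n,\quad\theta,\quad r,\quad\sigma .
\end{equation}
Each is chosen in terms of the preceding ones. The numbers $R,A,R',n$ are large, and $\delta,\theta,r,\sigma\le\eps^2$ are small. We put $R_0=3AR'$.

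Divide $\Lambda_L$ into $M^3$ \emph{cells} of side $\ell\in[\sigma\xi,2\sigma\xi)$, with $M$ a power of two. Let $\nu=\rho\ell^3$, which tends to infinity, and let $N_b$ be the number of particles in the cell $b$. An \emph{edge} $e$ is a pair of cells with a common face. We identify it with their union and write $N_e$ for its particle number. Lattice distances between cells are taken in the maximum norm. By Lemma~\ref{lem:LY},
\begin{equation}\label{eq:apriori}
\|\nabla_{x_1}\Psi\|^2\le C\rho,\qquad M^{-3}\sum_b\langle\Psi,|N_b/\nu-1|\Psi\rangle=o(1).
\end{equation}

\subsection{Reduction to a path measure}

For fixed $N$ and $L$, the ground state energy with potential $\min\{V,j\}$ tends to $E$ as $j\to\infty$, by Rellich's theorem and Fatou's lemma. We may therefore replace $V$ by a bounded potential $\widetilde V$ with $\min\{V,1\}\le\widetilde V\le V$, and then $\Psi$ by a smooth symmetric function close to it in $H^1$. This raises $\ee(\Psi)$ by at most $o(1)$ and preserves \eqref{eq:apriori}. The potential $\widetilde V$ depends on $N$, but no constant below depends on it. Let $\mathcal E=\langle\Psi,(H-E)\Psi\rangle$.

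\begin{lemma}\label{lem:smooth}
There is a symmetric $f_0\ge0$ with $\|f_0\|\le1$ such that $\Phi=e^{-3T(H-E)}f_0$ and $G=\Psi/\Phi$ satisfy
\[
\int|\Psi|^2\log|G|^2\le2+6T\mathcal E/\eps,\qquad\int\Phi^2|\nabla G|^2\le(1+2\eps)\mathcal E+\rho .
\]
\end{lemma}

\begin{proof}
Let $\Phi_0$ be $|\Psi|$ plus a small positive constant, normalized, and let $\Phi_t=e^{-t(H-E)}\Phi_0$. As the potential is bounded, $\Phi_t$ is Lipschitz and strictly positive. Set
\[
S(t)=\int|\Psi|^2\log(|\Psi|/\Phi_t),\qquad D(t)=\int\Phi_t^2|\nabla(\Psi/\Phi_t)|^2 .
\]
We can arrange that $S(0)\le1$. Since $\|\Phi_t\|\le1$, Jensen's inequality gives $S(t)\ge0$. From the identity $\Phi_t^2|\nabla(\Psi/\Phi_t)|^2=|\nabla\Psi|^2-\nabla(|\Psi|^2/\Phi_t)\cdot\nabla\Phi_t$ we get
\[
S'(t)=\big\langle|\Psi|^2/\Phi_t,(H-E)\Phi_t\big\rangle=\mathcal E-D(t).
\]
Thus $S(t)+\int_0^tD\le1+t\mathcal E$. Choose $t\in[3T,3T/\eps]$ at which $D$ is at most its mean over this interval, and take $f_0=\Phi_{t-3T}$.
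\end{proof}

We define $D_d=\lambda^2\int\Phi^2|\be_d\cdot\nabla_{x_1}G|^2$. The bound on $\sum_dD_d$ follows from the lemma.

Let $p_s$ be the heat kernel of $\Delta$ on $\Lambda_L$. For $s\le L^2$ the method of images gives
\begin{equation}\label{eq:heat}
cs^{-3/2}e^{-\dist(x,y)^2/4s}\le p_s(x,y)\le Cs^{-3/2}e^{-\dist(x,y)^2/8s},\qquad|\nabla p_s|\le Cs^{-2}.
\end{equation}
Let $\WW$ be the stationary measure of the corresponding Brownian motion, with Lebesgue measure as its one-time marginal. For trajectories $\omega_1,\dots,\omega_N$ write $X(s)=(\omega_i(s))_i$, and call $x_i=\omega_i(0)$ the \emph{midpoint} of the label $i$. With $f=e^{-T(H-E)}f_0$ and the total potential energy $\mathcal U$, put
\begin{equation}\label{eq:PP}
\PP(\mathrm d\omega)=f(X(-2T))\,\exp\Big(-\int_{-2T}^{2T}\big(\mathcal U(X(s))-E\big)\dd s\Big)f(X(2T))\prod_i\WW(\mathrm d\omega_i).
\end{equation}
This measure has mass at most one, and $X(0)$ has density $\Phi^2$. We regard $G$ as a function of $X(0)$. Then $\QQ=|G|^2\PP$ is a probability measure under which $X(0)$ has density $|\Psi|^2$. Lemma~\ref{lem:smooth} and Jensen's inequality give
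\begin{equation}\label{eq:entropy}
\EE_\QQ F\le C'L^3\lambda^{-2}+\log\int e^F\dd\PP
\end{equation}
for all bounded $F$.

\subsection{Regular trajectories}

Let $\tau=A^2\ell^2$, so that $\tau\le T$ for small $\sigma$. A trajectory is \emph{tame} if
\[
\dist(\omega(s),\omega(s'))\le R'\sqrt\tau\,(|s-s'|/\tau)^{1/3}\qquad\text{for }s,s'\in[-\tau,\tau].
\]
Two trajectories are \emph{aligned} if, at one of the times $-\tau,0,\tau$, one of their three coordinates differs by less than $r\ell$. Their interaction is $\cV(\omega,\omega')=\int_{-\tau}^\tau\widetilde V(\omega(s)-\omega'(s))\dd s$.

A triple $\by=(e,y_{-\tau},y_\tau)$, consisting of an edge and two points, is \emph{short} if $\dist(y_{\pm\tau},e)\le R\sqrt\tau$. For short $\by$ and $z\in e$, let $\BB_{\by,z}$ be the law of the Brownian bridge through $y_{-\tau}$, $y_0=z$ and $y_\tau$ at the times $-\tau,0,\tau$. By \eqref{eq:heat}, if $A$ is large then
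\begin{equation}\label{eq:flat}
z\mapsto p_\tau(y_{-\tau},z)p_\tau(z,y_\tau)\ \text{ varies on $e$ by a factor of at most }1+\eps .
\end{equation}
On an interval of length $\tau/2$ adjacent to $s_0\in\{-\tau,0,\tau\}$, the bridge has density at most $C_R$ with respect to Brownian motion started from $y_{s_0}$. Hence it is tame with probability at least $1-\eps$ if $R'$ is large, and
\begin{equation}\label{eq:bridge}
\BB_{\by,z}(\omega(s)\in\mathrm dx)\le C_R\,p_{|s-s_0|}(y_{s_0},x)\dd x\qquad\text{for }|s-s_0|\le\tau/2 .
\end{equation}

For $z,z'\in e$ let $\mathcal L(z,z')$ be the union of the three axis-parallel chords of $e$ that carry the path $z\to(z_1',z_2,z_3)\to(z_1',z_2',z_3)\to z'$. For a family $\Gamma$ of trajectories define
\[
\phi^\Gamma_\by(z)=\sum_{\omega'\in\Gamma}\int\cV(\omega,\omega')\,\BB_{\by,z}(\mathrm d\omega),\qquad
F^\Gamma_\by(z)=\fint_e\sup_{\mathcal L(z,z')}\phi^\Gamma_\by\dd z',\qquad\bar F^\Gamma_\by=\fint_eF^\Gamma_\by .
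\]
We call $\omega$ \emph{$\theta$-regular for $\Gamma$} if it is tame, if $\dist(\omega(\pm\tau),\omega(0))\le R\sqrt\tau$, and if
\begin{equation}\label{eq:regular}
\sum_{e\ni\omega(0)}\big(F^\Gamma_\by(\omega(0))+\bar F^\Gamma_\by\big)+\frac1\nu\#\{\omega'\in\Gamma\text{ aligned with }\omega:\dist(\omega(0),\omega'(0))\le2R_0\ell\}\le\theta,
\end{equation}
where $\by=(e,\omega(-\tau),\omega(\tau))$. The left side is increasing and subadditive in $\Gamma$. A label is \emph{regular} if its trajectory is $\theta$-regular for the family of all the others.

Let $\upsilon$ be the probability measure on $[-\tau,\tau]$ with mass $1/2$ at zero and density $(8\sqrt{\tau|s|})^{-1}$ elsewhere. Put
\[
N_b^*(\Gamma)=\sum_{\omega\in\Gamma}\int e^{-\dist(\omega(s),b)/\ell}\,\upsilon(\mathrm ds),
\]
and write $N_b^*$ if $\Gamma$ consists of all $N$ trajectories. A cell $b$ is \emph{spoiled} if $N_b^*>C_1\nu$, or $N_b<c_1\nu$, or it contains the midpoints of more than $\eps\nu$ irregular labels. Let $\cS$ be the set of cells within lattice distance $3R_0$ of a spoiled cell.

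\begin{lemma}\label{lem:peierls}
There are $C_1,c_1>0$, depending only on $V$, such that $\PP(S\subset\cS)\le e^{-c'\nu|S|}$ for every set $S$ of cells.
\end{lemma}

\begin{proof}
By a union bound, and since $\nu\to\infty$, it suffices to prove such an estimate for the event that all cells of $S$ are spoiled for the same reason. For the third reason we may assume in addition that $N_b^*\le C_1\nu$ on $S$.

\noindent\textbf{Step 1: particle numbers.} Apply Lemma~\ref{lem:density}(ii) with $g=c\sigma^2\sum_{b\in S}e^{-\dist(\cdot,b)/\ell}$, and average over time by Jensen's inequality. This gives $\int\exp(2c\sigma^2\sum_{b\in S}N_b^*)\dd\PP\le e^{C\sigma^2\nu|S|}$, which settles the first reason if $C_1$ is large. For the second, take $g=-c\sigma^2\sum_{b\in S}(\dist(\cdot,b^c)/\ell)^2$, where $b^c$ is the complement of $b$. We get $\int\exp(-2c\sigma^2\sum_{b\in S}N_b)\dd\PP\le e^{-\tilde c\sigma^2\nu|S|}$, and we take $c_1$ small.

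\noindent\textbf{Step 2: one free trajectory.} Fix $\Gamma$ with $N_b^*(\Gamma)\le C_1\nu$, and let $\omega$ have the law $\ell^{-3}\1(\omega(0)\in b)\WW$. In this step $C''$ depends only on $V,R,A,R'$. By \eqref{eq:bridge},
\[
\phi^\Gamma_\by(z)\le C''\sum_{s_0\in\{0,\pm\tau\}}\sum_{\omega'\in\Gamma}\int_{-\tau}^\tau\!\int p_{|s-s_0|}(y_{s_0},x)\widetilde V(x-\omega'(s))\dd x\dd s .
\]
The transverse coordinates of each chord in \eqref{eq:regular} have density at most $C\ell^{-2}$. By \eqref{eq:heat}, the supremum of $p_{|s|}(\cdot,x)$ over the chord therefore has mean at most $C''\ell^{-2}|s|^{-1/2}e^{-\dist(x,b)/\ell}$. The points $\omega(\pm\tau)$ have density at most $\ell^{-3}$, so the kernels with $s_0=\pm\tau$ obey the same bound on the event that $\by$ is short. Moreover, at most $C''\nu$ members of $\Gamma$ have their midpoint within $2R_0\ell$ of $b$, and each is aligned with $\omega$ with probability at most $18r$.

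On the event $\dist(\omega(\pm\tau),\omega(0))\le R\sqrt\tau$, the left side of \eqref{eq:regular} thus has mean at most $C''(\nu/\ell+r)\le C''(\sigma^2+r)$. By the order \eqref{eq:order}, we can make the probability that $\omega$ is not $\theta/2$-regular for $\Gamma$ smaller than $\eps^4$.

\noindent\textbf{Step 3: many irregular labels.} Choose $\lceil\eps\nu\rceil$ irregular labels in each cell of $S$, and colour all $N$ labels red or blue by fair coins. By subadditivity, each chosen label is, with probability at least $1/4$, red and not $\theta/2$-regular for the blue ones. By monotonicity there are then $k=\lceil\eps\nu|S|/4\rceil$ labels, at most $\nu$ in each cell of $S$, none of which is $\theta/2$-regular for the remaining $N-k$.

We count such $k$-tuples with Lemma~\ref{lem:density}(iii), taking for $z_1,\dots,z_k$ the centres of their cells. By Step 2 and Cauchy--Schwarz, each trajectory contributes at most $C\ell^3\eps^2$ to the integral there. The probability is at most $|S|^k(C\nu\eps^2)^k/k!\le(C\eps)^k$.
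\end{proof}

\subsection{Localization to a tube}

We prove Proposition~\ref{prop:main} for $d=1$. Let $m=\lfloor h\lambda/\ell\rfloor$, which tends to infinity, and let $w$ be the power of two with $m\le w^2<4m$. A \emph{tube} $U$ is a box of $(m+1)\times w\times w$ cells. Its cross-section belongs to the dyadic tiling, and its position in the first direction is arbitrary. Edges parallel to $\be_1$ are \emph{longitudinal}. We write
\[
\Av a_U=w^2M^{-3}\sum_Ua_U,\qquad\text{so that }\Av1\le1 .
\]

Let $p=n/(2\nu)$. Independently of everything else, give each label one of the six directions $\pm\be_d$ with probability $p$ each, and no direction otherwise. We include these variables in $\PP$ and $\QQ$. A label is \emph{marked on $e$} if its midpoint lies in one cell of $e$ and its direction points to the other. Given the trajectories, this has probability $p\1(x_i\in e)$.

Now fix a tube $U$. A label marked on an edge $e$ of $U$ is \emph{enrolled} if it is tame and $\by_i=(e,\omega_i(-\tau),\omega_i(\tau))$ is short. Two distinct enrolled labels are \emph{neighbours} if their edges are within distance $R_0\ell$. Enrolled labels that are not neighbours do not interact during $[-\tau,\tau]$. Let $\phi_i,F_i,\bar F_i$ be the above functions for $\by_i$ and the family of non-enrolled trajectories. Set $n_*=C_2R_0^3n$, with $C_2$ large depending only on $V$. An enrolled label $i$ is \emph{active} if
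\begin{itemize}
\item $F_i(x_i)\le\eps$ and $\bar F_i\le\eps^2$;
\item it has at most $n_*$ neighbours and is aligned with none of them.
\end{itemize}
Let $I$ be the set of active labels. Let $n_e$ and $\tilde n_e$ be the numbers of active and of marked labels on $e$.

Let $\cF$ be generated by $I$, the edges of the active labels, their trajectories outside $(-\tau,\tau)$, and all data of the other labels. An inactive enrolled label can be aligned only with inactive neighbours, so it stays inactive when the active trajectories vary subject to their own constraints. The conditional law of the active trajectories under $\PP$, given $\cF$, is therefore
\begin{equation}\label{eq:pi}
\pi\ \propto\ \prod_{i\in I}\pi_i(\mathrm d\omega_i)\prod_{\{i,j\}\subset I\text{ neighbours}}\chi_{ij},\qquad\chi_{ij}=e^{-\cV(\omega_i,\omega_j)}\1(\omega_i,\omega_j\text{ not aligned}).
\end{equation}
Here $\pi_i$ is the Brownian bridge between $\omega_i(\pm\tau)$, restricted to tame trajectories with $x_i\in e$ and $F_i(x_i)\le\eps$, weighted by $e^{-\cV}$ for each non-enrolled label and by $\chi_{ij}$ for each inactive neighbour, and normalized.

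Fix $i\in I$ on the edge $e$, and fix all other trajectories, so that $G$ is a function of $z=x_i$. Call $z\in e$ \emph{separated} if each of its coordinates differs by at least $r\ell$ from that of $x_j$, for every neighbour $j$. Let
\[
\cD_i=\{z\in e:\ z\text{ is separated and }F_i(z)\le\eps\}.
\]
Let $\vartheta_i$ be the law of $x_i$ under \eqref{eq:PP}, conditioned only on the other trajectories, on $\omega_i$ outside $(-\tau,\tau)$, and on $x_i\in e$. Let $\partial_e$ be the derivative along $e$. Let $t_e$ be the tent function on $e$, equal to one on the common face and to zero on the two end faces. With a large constant $C_3$, define
\[
d_i^2=\ell^2\int_e\big(2t_e|\partial_eG|^2+C_3\sqrt\eps\,|\nabla_zG|^2\big)\dd\vartheta_i .
\]

\begin{lemma}[One active label]\label{lem:one}\
\begin{enumerate}[(i)]
\item We have $|\cD_i|\ge(1-2\eps)|e|$. Under $\pi$, the law of $x_i$ given the other trajectories is supported on $\cD_i$, where it has density $1+O(\eps)$ with respect to the uniform law on $e$. The same holds under $\pi_i$ with a possibly larger set. For every active neighbour $j$ and every tame $\omega_j$ with the prescribed endpoints,
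\begin{equation}\label{eq:weak}
\int(1-\chi_{ij})\dd\pi_i\le1/(nn_*).
\end{equation}
\item The variance of $G$ on $\cD_i$ is at most $C\ell^2\int|\nabla_zG|^2\dd\vartheta_i\le C'd_i^2$.
\item If $\cA,\cA'\subset\cD_i$ lie in the two different cells of $e$ and each fills a fraction at least $1-8\eps$ of its cell, then $|\fint_\cA G-\fint_{\cA'}G|\le d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $j$ be a neighbour and $\dist(z,x_j)\ge r\ell$. Since $\omega_j$ is tame, for $|s-s_0|\le c'\tau$ the support of $\widetilde V(\cdot-\omega_j(s))$ is at distance at least $r\ell/2$ from $y_{s_0}$. By \eqref{eq:bridge}, the density of the bridge on this support is at most $C'\ell^{-3}$ at all times. Hence
\begin{equation}\label{eq:pair}
\int\cV(\omega,\omega_j)\,\BB_{\by_i,z}(\mathrm d\omega)\le C'/\ell=o(1).
\end{equation}
Put $\mathsf s(z)=\int\1(\omega\text{ tame})\exp(-\sum_{j\ne i}\cV(\omega,\omega_j))\,\BB_{\by_i,z}(\mathrm d\omega)\le1$. It follows that
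\begin{equation}\label{eq:survive}
\mathsf s(z)\ge1-2\eps-\phi_i(z)\quad\text{if $\dist(z,x_j)\ge r\ell$ for all neighbours $j$.}
\end{equation}
The non-separated points fill a fraction at most $6n_*r\le\eps$ of $e$. So does $\{F_i>\eps\}$, by Markov's inequality. The conditional density of $x_i$ is proportional to $\1_{\cD_i}\mathsf s$ times the function in \eqref{eq:flat}, and $\phi_i\le F_i\le\eps$ on $\cD_i$. This proves the claim for $\pi$. For $\pi_i$ we omit the active neighbours. Finally, by \eqref{eq:pair} the left side of \eqref{eq:weak} is at most $Cr+o(1)$.

(ii) By \eqref{eq:flat}, $\vartheta_i$ has density at least $\mathsf s/(1+\eps)$ with respect to the uniform law. Call $z'$ a partner of $z\in\cD_i$ if $z'$ is separated and $\phi_i\le1/4$ on $\mathcal L(z,z')$. The partners of $z$ fill a fraction at least $1-5\eps$ of $e$, so any two points of $\cD_i$ have half of $e$ as common partners. Thus the variance is at most
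\[
C\fint_e\fint_e\1(z\in\cD_i,\ z'\text{ a partner of }z)\,|G(z)-G(z')|^2\dd z\dd z'.
\]
Each point of $\mathcal L(z,z')$ shares a coordinate with $z$ or $z'$, so $\mathsf s\ge1/2$ there by \eqref{eq:survive}. We get $|G(z)-G(z')|^2\le C\ell\int_{\mathcal L(z,z')}\mathsf s|\nabla_zG|^2$. Each of the three chords is uniformly distributed, and (ii) follows.

(iii) Let $\ell\be$ be the translation from the cell of $\cA$ to that of $\cA'$. Let $\cA_0$ be the set of $z\in\cA$ such that $z+\ell\be\in\cA'$ and $\phi_i\le\eps$ on the chord through $z$ in the direction $\be$. Since $\bar F_i\le\eps^2$, this set fills a fraction at least $1-17\eps$ of the cell. On these chords $\mathsf s\ge1-3\eps$, and Cauchy--Schwarz gives
\[
\Big|\fint_{\cA_0}\big(G(z+\ell\be)-G(z)\big)\dd z\Big|^2\le\ell\fint_{\cA_0}\int_0^\ell|\partial_eG(z+t\be)|^2\dd t\dd z\le(1+C\eps)\ell^2\int2t_e|\partial_eG|^2\dd\vartheta_i .
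\]
Replacing $\cA_0$ and $\cA_0+\ell\be$ by $\cA$ and $\cA'$ changes each mean by at most $C\sqrt\eps$ times the standard deviation of $G$ on $\cD_i$. Now use (ii).
\end{proof}

For any $\psi\ge0$, the definition of $\vartheta_i$ gives
\[
\int\1(i\text{ marked on }e)\Big(\int\psi\dd\vartheta_i\Big)\dd\PP=p\int\1(x_i\in e)\,\psi\dd\PP .
\]
The tent functions of the longitudinal edges sum to at most one, each such edge lies in at most $m$ tubes, and $2pN=nM^3$. Let $I_\parallel$ be the set of active labels on longitudinal edges, and let $I_\perp=I\setminus I_\parallel$. Since $m\ell\le h\lambda$, we obtain
\begin{equation}\label{eq:sumd}
\frac m{nw^2}\Av\int\sum_{i\in I_\parallel}d_i^2\dd\PP\le h^2(D_1+C\sqrt\eps),\qquad\frac m{nw^2}\Av\int\sum_{i\in I}d_i^2\dd\PP\le Ch^2 .
\end{equation}

\begin{lemma}[Poincar\'e inequality in a tube]\label{lem:poincare}
Let $\bar G=\EE_\pi G$ and $v_U=\int|G-\bar G|^2\dd\PP$. Then $\Av v_U\le C'h^2$.
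\end{lemma}

\begin{proof}
We use Dobrushin's argument, see also \cite{W}. By \eqref{eq:weak}, changing $\omega_j$ changes the conditional law of a neighbour by at most $C/(nn_*)$ in total variation. It does not affect the other conditional laws. The operator that resamples one uniformly chosen active trajectory therefore contracts the sum of the coordinatewise oscillations of a bounded function by the factor $1-1/(2|I|)$. It is self-adjoint on $L^2(\pi)$, so its spectral gap is at least $1/(2|I|)$. This means that $\Var_\pi G\le2\sum_i\EE_\pi\Var_\pi(G\mid\omega_j,\,j\ne i)$. By Lemma~\ref{lem:one}, the right side is at most $C'\sum_i\EE_\pi d_i^2$. Now apply \eqref{eq:sumd} and $w^2<4m$.
\end{proof}

A cell of $U$ is \emph{bad} if it belongs to an edge of $U$ with $n_e<c_1n/2$. Let $B$ be the set of bad cells. Take $\delta$ and the function $\mathfrak f$ from Lemma~\ref{lem:paths}, and let $\cG_U=\{\mathfrak f(B)\le\eps\}\in\cF$. On this event the tube is crossed by many paths that avoid $B$.

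\begin{lemma}[Most tubes are good]\label{lem:good}
We have $\QQ(\cG_U^c)\le2\eps+z_U$, where $z_U\ge0$ and $\Av z_U\le C'h^2+o(1)$. Moreover, for every edge $e$ of $U$,
\begin{equation}\label{eq:counts}
\EE_\QQ\big(|\tilde n_e-n|+|n_e-n|\big)\le n(C\eps+\iota_e),
\end{equation}
where $\iota_e\ge0$ does not depend on $U$ and $M^{-3}\sum_e\iota_e=o(1)$.
\end{lemma}

\begin{proof}
Fix the trajectories. Call a cell $b\notin\cS$ unlucky if one of the following occurs:
\begin{itemize}
\item on some edge containing $b$, the number of regular marked labels falls below its mean by more than $\eps n$;
\item more than $n_*$ marked labels have their midpoints within lattice distance $3R_0$ of $b$;
\item a regular label marked on an edge containing $b$ is aligned with another marked label whose midpoint is within $2R_0\ell$ of its own.
\end{itemize}
By Chebyshev's inequality and \eqref{eq:regular}, this has probability at most $C/(\eps^2n)+Cn^2\theta$. Such events are independent for cells more than $6R_0$ apart. By the choice of $n$ and $\theta$, a set $S$ disjoint from $\cS$ consists of unlucky cells with probability at most $\delta^{|S|}$.

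If $b\notin\cS$ is not unlucky, then all regular labels marked on an edge $e\ni b$ of $U$ are active. Hence
\begin{equation}\label{eq:ne}
n_e\ge n\big(N_e/(2\nu)-2\eps\big)\ge c_1n/2,
\end{equation}
and $b\notin B$. Recall that $\mathfrak f(B)=\sum_Sa_S\1(S\subset B)$. Its mean over the directions is at most
\[
\sum_Sa_S\sum_{S'\subset S\cap\cS}\delta^{|S\setminus S'|}\le\eps^2+\mathfrak f_U,
\]
where $\mathfrak f_U$ collects the terms with $S'\ne\emptyset$. By Markov's inequality we may take $z_U=\QQ(\mathfrak f_U>\eps^2)$.

Suppose that events $Z_1,\dots,Z_k$ are such that any $j$ of them occur together with $\PP$-measure at most $e^{-c'\nu j}$. Then \eqref{eq:entropy} with $F=\frac12c'\nu\sum_j\1_{Z_j}$ gives
\begin{equation}\label{eq:transfer}
\sum_j\QQ(Z_j)\le C'L^3/(\lambda^2\nu)+k\cdot o(1)=C'M^3/(\rho\lambda^2)+k\cdot o(1).
\end{equation}
Let $q=e^{-c'\nu}$ be the constant of Lemma~\ref{lem:peierls}. If we replace each $\1(S'\subset\cS)$ in $\mathfrak f_U$ by $q^{|S'|}$, we get at most $(q/\delta)\sum_Sa_S(2\delta)^{|S|}\le\eps^2q/\delta$. So the product of $\mathfrak f_U/\eps^2$ over $j$ disjoint tubes has $\PP$-integral at most $(q/\delta)^j$. The tubes split into at most $Cm$ disjoint families, and \eqref{eq:transfer} applies to each. This gives
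\[
\Av z_U\le C'w^2m/(\rho\lambda^2)+o(1)\le C'h^2/(\rho\ell^2)+o(1)\le C'h^2+o(1).
\]
Also by \eqref{eq:transfer}, $M^{-3}\sum_b\QQ(b\in\cS)=o(1)$. Given the trajectories, $\tilde n_e\ge n_e$ is binomial with mean $nN_e/(2\nu)$. With \eqref{eq:ne} this proves \eqref{eq:counts} for $\iota_e=C\EE_\QQ|N_e/(2\nu)-1|+\QQ(e\text{ meets }\cS)$. The average of $\iota_e$ is $o(1)$ by \eqref{eq:apriori}.
\end{proof}

\subsection{Moving a particle through the tube}\label{sec:chains}

We work conditionally on $\cF$. A \emph{chain} $\bi=(i_1,\dots,i_q)$ is a sequence of active labels whose edges form a self-avoiding path of cells $b_0,\dots,b_q$.

For $1\le k<q$ we define the law $\varpi_k$ of a \emph{pair} of trajectories, with labels $i_k$ and $i_{k+1}$ and a common midpoint in $b_k$. The law of the midpoint is proportional to the minimum of the midpoint laws of $\pi_{i_k}$ and $\pi_{i_{k+1}}$. Given the midpoint, the trajectories are independent and have the conditional laws of $\pi_{i_k}$ and $\pi_{i_{k+1}}$. By Lemma~\ref{lem:one}(i) the minimum has mass at least $1/3$. So the marginals of $\varpi_k$ have densities at most $3$ with respect to $\pi_{i_k}$ and $\pi_{i_{k+1}}$.

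Define a probability measure $\mathbb J_\bi$ as follows. Sample the trajectories with labels in $I\setminus\bi$ from their marginal under $\pi$. Given these, sample the pairs from the law proportional to $\prod_k\varpi_k\prod\chi$. The last product runs over any two trajectories whose labels are neighbours and which do not form a pair.

Let $i=i_k$. From the $j$-th pair keep the trajectory labelled $i_j$ if $j<k$, and the one labelled $i_{j+1}$ if $j\ge k$. We obtain a configuration indexed by $I\setminus\{i\}$, which we call the \emph{configuration without $i$}. Together with the inactive labels it has $N-1$ midpoints. The point of the construction is that their unordered set $Y$ does not depend on $k$. Let $W_{\bi,i}$ be the density of the configuration without $i$ with respect to the corresponding marginal of $\pi$.

For two paths, let $\cX$ be the number of edges of either path that are within lattice distance $R_0+1$ of the other path.

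\begin{lemma}\label{lem:second}
If the chains $\bi$ and $\bi'$ both contain $i$, then $\EE_\pi[W_{\bi,i}W_{\bi',i}]\le3^{|\bi\cap\bi'|-1}e^{C\cX/n}$.
\end{lemma}

\begin{proof}
Consider an integral of a product of factors $\chi$ against a product of measures $\pi_j$ or $\varpi_k$. Deleting one factor that involves an integration variable increases the integral by a factor of at most $1+C/(nn_*)$. To see this, integrate first over that trajectory or pair. By \eqref{eq:weak}, its other factors, of which there are at most $4n_*$, have a product with integral at least $1/2$. The deleted factor lowers this integral by at most $3/(nn_*)$.

Let $Z$ be the integral, against $\prod_{j\in\bi}\pi_j$, of the factors in \eqref{eq:pi} that involve $\bi$. Let $\widetilde Z$ be the corresponding integral for the pairs in $\mathbb J_\bi$, and let $Z_i=\int\prod_j\chi_{ij}\dd\pi_i\ge1-1/n$. Then
\[
W_{\bi,i}=\frac{Z\,\psi}{Z_i\,\widetilde Z}.
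\]
Here $\psi$ is the product of the marginal densities $\varphi_j\le3$, $j\in\bi\setminus\{i\}$, of the kept trajectories, times the conditional expectation under $\prod_k\varpi_k$ of the factors that involve a discarded trajectory.

Let $\mathcal K$ be the set of labels of either chain that belong to the other chain or have a neighbour in it. Then $1\le|\mathcal K|\le\cX$. A superscript $\circ$ means that all factors involving a label in $\mathcal K$ have been deleted. There are at most $4n_*\cX$ of them, so
\[
W_{\bi,i}\le e^{C\cX/n}Z^\circ\psi^\circ/\widetilde Z^\circ,
\]
and likewise for $\bi'$. Condition on the trajectories outside $\bi\cup\bi'$. No remaining factor links the two chains, so $Z^\circ$ and $\widetilde Z^\circ$ are now constants. For the same reason, the conditional law of the trajectories in $\bi\cup\bi'$ is at most
\[
e^{C\cX/n}\,\frac{\Pi^\circ}{Z^\circ}\,\frac{\Pi'^\circ}{Z'^\circ}\prod_{j\in\bi\cup\bi'}\pi_j,
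\]
where $\Pi^\circ$ is the integrand of $Z^\circ$.

The function $\Pi^\circ\psi^\circ/\widetilde Z^\circ$ is a probability density with respect to $\prod_{j\in\bi}\pi_j$, and it does not depend on $\omega_i$. Let $j\ne i$ be a common label. Both labels of its pair lie in $\mathcal K$, so this density depends on $\omega_j$ only through the factor $\varphi_j$. The product of the densities for $\bi$ and $\bi'$ therefore has integral $\prod_j\int\varphi_j\varphi_j'\dd\pi_j\le3^{|\bi\cap\bi'|-1}$.
\end{proof}

On $\cG_U$ we choose a random chain. Take $y$ uniformly in the cross-section. If it lies in the set $\cY$ of Lemma~\ref{lem:paths}, take the random path from $(0,y)$ to $(m,y)$ given there, and choose one active label uniformly on each of its edges. Define
\[
\overline W_i=\EE\big[\1(y\in\cY,\ i\in\bi)\,W_{\bi,i}\big],\qquad W_{y,i}=\EE\big[W_{\bi,i}\,\big|\,y,\ i\in\bi\big].
\]
We use the second function only for $y\in\cY$ and $i$ on the first or last edge of the path. These two edges are determined by $y$.

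Two independent chains pick the same label on a common edge $e$ with probability $1/n_e\le C/n$. Averaging over the labels thus turns the bound of Lemma~\ref{lem:second} into $e^{C\cX/n}$. By \eqref{eq:EIT}, the mean of $(1+\cX)(e^{C\cX/n}-1)$ is at most $\eps$ for large $n$. Since $\EE_\pi W_{y,i}=1$, we get, with norms in $L^2(\pi)$,
\begin{equation}\label{eq:ends}
w^{-2}\sum_{y\in\cY}\max_i\|W_{y,i}-1\|^2\le\eps .
\end{equation}
In the same way, the sum of $\|\overline W_i\|^2$ over the labels on any set of edges is at most $\sum_eq_e^2/n_e+C\eps/n$, with $q_e$ from Lemma~\ref{lem:paths}. If $q_e>0$ then $n/n_e\le1+C|n_e-n|/n$. Let $\iota_U$ be the mean of $\iota_e$ over the longitudinal edges of $U$. Then \eqref{eq:occupation} and \eqref{eq:counts} give
\begin{equation}\label{eq:bulk}
\int_{\cG_U}\sum_{i\in I_\parallel}\|\overline W_i\|^2\dd\QQ\le\frac m{nw^2}(1+C\sqrt\eps+C\iota_U),\qquad
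\int_{\cG_U}\sum_{i\in I_\perp}\|\overline W_i\|^2\dd\QQ\le\frac{C\eps\,m}{nw^2}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:main}}

We write $X^i$ for the midpoints other than $x_i$. We use several times that $\int|\bar G|^2\psi\dd\PP\le\EE_\QQ\psi$ for $\cF$-measurable $\psi\ge0$.

\begin{proof}[Proof of (a)]
For a cell $b$ and $Y\in\Lambda_L^{N-1}$ let $\mathcal M_b(Y)=M^3\int_b(\Psi|\Psi|)(x,Y)\dd x$. Let $b=(0,y)$ and $b'=(m,y)$ be opposite end cells of a tube $U$, and let $e$ be the longitudinal edge of $U$ containing $b$. For symmetric $\psi$ with $|\psi|\le1$,
\[
\int\mathcal M_b\,\psi\dd Y=\frac2n\int G|G|\sum_{i\text{ marked on }e}\1(x_i\in b)\,\psi(X^i)\dd\PP .
\]
Let $\cG=\cG_U\cap\{y\in\cY\}$. We make four replacements on the right side.
\begin{enumerate}[1.]
\item Restrict to $\cG$, and replace $n^{-1}\sum_i$ by the average over the active labels on $e$. By \eqref{eq:counts} the error is at most $C(\eps+\iota_e+\QQ(\cG^c))$. The mean of $\QQ(\cG^c)$ over $y$ is at most $3\eps+z_U$.
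\item Replace $G|G|$ by $\bar G|\bar G|$. The error is at most $Cv_U^{1/2}$.
\item Replace $2\1(x_i\in b)$ by one. By Lemma~\ref{lem:one}(i) the error is at most $C\eps$.
\item Replace $\EE_\pi\psi(X^i)$ by $\EE_\pi[W_{y,i}\psi(X^i)]$. By \eqref{eq:ends} the mean error over $y$ is at most $\sqrt\eps$.
\end{enumerate}
All these bounds are uniform in $\psi$. The result is $\int_\cG\bar G|\bar G|\,\EE[\psi(Y)\mid y]\dd\PP$, where $Y$ is sampled from $\mathbb J_\bi$ for the random chain. Starting from $b'$ leads to the same expression. By Lemmas~\ref{lem:poincare} and~\ref{lem:good},
\[
M^{-3}\sum_b\|\mathcal M_b-\mathcal M_{b+m\be_1}\|_{L^1}\le C\sqrt\eps+C'h+o(1).
\]
Let $\Psi^\flat$ be the cell average of $\Psi$ in the first variable. By \eqref{eq:apriori} and the Poincar\'e inequality on cells, $\|\Psi-\Psi^\flat\|\le C\sigma$. So the last bound also holds with $\Psi^\flat$ in place of $\Psi$. Since $|a-a'|^2\le2\big|a|a|-a'|a'|\big|$ for $a,a'\in\mathbb C$, we obtain (a) for the translation by $m\ell$. The remaining translation is shorter than $\ell$ and contributes at most $C\sigma^2$ by \eqref{eq:apriori}.
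\end{proof}

\begin{proof}[Proof of (b)]
Let $\sgn a=a/|a|$, with $\sgn0=1$. For $x\in\Omega$ put
\[
g(x,Y)=\big|G(x,Y)-|G(x,Y)|\,u(x)\sgn\Theta_\Omega(Y)\big| .
\]
Then $\int\Phi^2g^2\le4\eta^2$. Consider a tube contained in one window. As $w\ell/\lambda\to0$, the function $u$ is constant on each of its two end layers, with values $u_0$ and $u_1$. Let $[u]_U=|u_0-u_1|$, and set $[u]_U=0$ for all other tubes. The left side of (b) equals $\Av\min\{h^{-2}[u]_U^2,K\}+o(1)$.

Take a chain from $b_0=(0,y)$ to $b_q=(m,y)$ and a sample of $\mathbb J_\bi$. Compute $\cD_{i_k}$ and $d_{i_k}$ in the configuration without $i_k$. Let $\cA_k=b_k\cap\cD_{i_k}\cap\cD_{i_{k+1}}$, omitting the undefined set when $k=0$ or $k=q$, and let $a_k=\fint_{\cA_k}G(z,Y)\dd z$. By symmetry, the function $G(\cdot,Y)$ is the same in all these configurations. Lemma~\ref{lem:one}(iii) gives
\[
|a_0-a_q|\le\sum_{k=1}^qd_{i_k}.
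\]
On the other hand, $|\alpha u_0-\alpha'u_1|\ge\min\{\alpha,\alpha'\}[u]_U$ for $\alpha,\alpha'\ge0$. Taking for $\alpha,\alpha'$ the means of $|G|$ over $\cA_0,\cA_q$, we find
\[
|a_0-a_q|\ge[u]_U\Big(|\bar G|-\sum_{k\in\{0,q\}}\fint_{\cA_k}|G-\bar G|\Big)-\sum_{k\in\{0,q\}}\fint_{\cA_k}g .
\]
We average over $\mathbb J_\bi$ and the random chain. By Lemma~\ref{lem:one}(i), the mean of a nonnegative function over $\cA_0$ or $\cA_q$ is at most $C$ times its conditional expectation under $\pi$. With \eqref{eq:ends} and Cauchy--Schwarz we get, on $\cG_U$,
\begin{equation}\label{eq:telescope}
[u]_U\big((1-\eps)|\bar G|-C(\Var_\pi G)^{1/2}\big)\le\sum_{i\in I}\|\overline W_i\|\,\|d_i\|+Cg_U .
\end{equation}
Here $g_U^2=(nw^2)^{-1}\sum_i\EE_\pi g(x_i,X^i)^2$, with the sum over the active labels on the first and last layers of longitudinal edges. Note that $\Av\int g_U^2\dd\PP\le C\eta^2$.

Call $U$ exceptional if $z_U+v_U^{1/2}+\iota_U>\eps$. By Lemmas~\ref{lem:poincare} and~\ref{lem:good}, $\Av\1(U\text{ exceptional})\le C'h^2+o(1)$. These tubes contribute at most $C'Kh^2+o(1)$ to the left side of (b).

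For any other tube, multiply \eqref{eq:telescope} by $|\bar G|$ and integrate over $\cG_U$ with respect to $\PP$. Since $\int_{\cG_U}|\bar G|^2\dd\PP\ge\QQ(\cG_U)-v_U$, the left side becomes at least $(1-C\eps)[u]_U$. On the right we apply Cauchy--Schwarz to $I_\parallel$ and $I_\perp$ separately and use \eqref{eq:bulk}. After squaring,
\[
[u]_U^2\le\frac m{nw^2}\int\Big(\sum_{i\in I_\parallel}d_i^2+C\sqrt\eps\sum_{i\in I}d_i^2\Big)\dd\PP+C'\int g_U^2\dd\PP .
\]
Averaging over the tubes and using \eqref{eq:sumd} proves (b).
\end{proof}

\section{Proofs of Theorems~\ref{thm:kin}, \ref{thm:BEC} and~\ref{thm:Gamma}}\label{sec:proofs}

We return to the original potential $V$. Let $\gamma$ be the one-particle density matrix of $\Psi$ on $\Lambda_L$, with trace one. For a window $\Omega$, let $\gamma_\Omega$ be the operator $J\1_\Omega\gamma\1_\Omega$, carried unitarily to $L^2(\Lambda)$.

\subsection{The limit in one window}

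\begin{proposition}\label{prop:limit}
Let $\ee(\Psi)\to\ee<\infty$ along an admissible sequence. There are a subsequence and a probability measure $\mathsf m$ on $H^1(\Lambda;\mathbb S^1)$ such that
\[
J^{-1}\sum_\Omega\gamma_\Omega\to\int\proj u\dd\mathsf m(u)\ \text{ in trace norm},\qquad\int\|\nabla u\|_2^2\dd\mathsf m(u)\le\ee .
\]
Periodicity of $u$ is asserted only when the window is the torus. If $J=1$, then also $\gamma_\Psi^{(k)}\to\int\proj{u^{\otimes k}}\dd\mathsf m$ for all $k$.
\end{proposition}

\begin{proof}
\textbf{Step 1: measuring a few particles.} Fix an orthonormal basis $(f_a)$ of $L^2(\Lambda)$. Choose vectors $\varphi_1,\varphi_2,\dots$ with $\sum_j\proj{\varphi_j}=1$ such that each $|f_a\rangle\langle f_b|$ is a finite linear combination of the $\proj{\varphi_j}$. A convex combination of countably many orthonormal bases will do. Copying these vectors into every window defines a one-particle measurement with outcomes $(\Omega,j)$.

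Apply it to $k\le\sqrt\lambda J=o(N)$ particles. Each outcome $o$ leaves a normalized symmetric state $\Psi^o$ of $N-k$ particles. Since $V\ge0$, the mean energy of these states is at most $\langle\Psi,H\Psi\rangle$. By \eqref{eq:chem}, $E_{N,L}-E_{N-k,L}\le Ck\rho=o(N/\lambda^2)$. Hence
\begin{equation}\label{eq:meanenergy}
\EE\,\ee(\Psi^o)\le\ee+o(1),\qquad\EE\,\gamma^o_\Omega=\gamma_\Omega .
\end{equation}
From now on $\Omega$ is a uniformly chosen window, and $\EE$ includes the average over it.

Let $\alpha_j=\langle\varphi_j,\gamma^o_\Omega\varphi_j\rangle$. This is $J$ times the conditional probability that the next outcome is $(\Omega,j)$. It is a martingale in $k$, and $\EE\sum_j\alpha_j=1$. Let $\alpha_{jl}$ be $J^2$ times the conditional probability that the next two outcomes are $(\Omega,l)$ and $(\Omega,j)$. After the outcome $(\Omega,l)$, the value of $\alpha_j$ becomes $\alpha_{jl}/\alpha_l$.

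The number $\EE\sum_j2^{-j}e^{-\alpha_j}\in[0,1]$ increases with $k$. We fix $k\le\sqrt\lambda J$ at which its increment is at most $1/(\sqrt\lambda J)$. Since $e^{-t}-e^{-s}+e^{-s}(t-s)\ge ce^{-s}\min\{|t-s|,|t-s|^2\}$, this gives
\[
\EE\sum_{j,l}2^{-j}e^{-\alpha_j}\min\Big\{|\alpha_{jl}-\alpha_j\alpha_l|,\ \frac{|\alpha_{jl}-\alpha_j\alpha_l|^2}{\alpha_l}\Big\}\le\frac C{\sqrt\lambda}.
\]
So $\alpha_{jl}-\alpha_j\alpha_l\to0$ in probability. By linearity, every matrix element of the rescaled two-particle density matrix of $\Psi^o$ in $\Omega$ approaches that of $\gamma^o_\Omega\otimes\gamma^o_\Omega$. The former is unchanged when its two right indices are exchanged. Therefore every $2\times2$ minor of $\gamma^o_\Omega$ in the basis $(f_a)$ tends to zero in probability.

\noindent\textbf{Step 2: compactness.} Let $\Pi_l$ project onto the functions that are constant on the dyadic cubes of side $2^{-l}$ in $\Lambda$. With $\nabla_{d,h}$ rescaled to $\Lambda$, we have
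\[
\|(1-\Pi_l)f\|^2\le\sum_d2^l\int_0^{2^{-l}}\|\nabla_{d,h}f\|^2\dd h .
\]
The outcomes with $\ee(\Psi^o)>\ee_0$ have probability at most $(\ee+o(1))/\ee_0$. To the others we apply Proposition~\ref{prop:main}(a). Letting $l\to\infty$, $\eps\to0$ and $\ee_0\to\infty$ in this order gives
\begin{equation}\label{eq:tight}
\lim_{l\to\infty}\limsup_{N\to\infty}\EE\Tr(1-\Pi_l)\gamma^o_\Omega=0 .
\end{equation}
In the same way, \eqref{eq:apriori} gives $\EE\big|\Tr\1_S\gamma^o_\Omega-|S|\big|\to0$ for every dyadic cube $S\subset\Lambda$.

The laws of $\gamma^o_\Omega$ are thus tight in the trace class. Along a subsequence they converge, and by Step 1 the limit is the law of $\proj u$ for a random $u$ with $|u|=1$ almost everywhere. Call the law of $u$ $\mathsf m$. If $u^o_\Omega$ is a normalized top eigenvector of $\gamma^o_\Omega$, then $\EE\|\gamma^o_\Omega-\proj{u^o_\Omega}\|_1\to0$. Together with \eqref{eq:meanenergy}, this proves the convergence of $J^{-1}\sum_\Omega\gamma_\Omega$. The statement for $J=1$ follows because a state whose one-particle density matrix is close to $\proj u$ has its $k$-particle density matrix close to $\proj{u^{\otimes k}}$.

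\noindent\textbf{Step 3: the energy.} Fix $\ee_0$. Along a further subsequence, the laws restricted to $\{\ee(\Psi^o)\le\ee_0\}$ converge to a measure $\mathsf m_0\le\mathsf m$ of mass at least $1-\ee/\ee_0$. Fix $\eps$. We may assume that $\EE[D_d(\Psi^o)\1(\ee(\Psi^o)\le\ee_0)]\to\bar D_d$. Then $\sum_d\bar D_d\le\ee+C\eps$.

Apply Proposition~\ref{prop:main}(b) to $\Psi^o$, with the function given in each window by $\sgn\Pi_lu^o_\Omega$ and with the optimal $\Theta_\Omega$. Pointwise, $|u-\sgn\Pi_lu|\le2|u-\Pi_lu|+||u|-1|$. By Step 2, both $\EE\|u^o_\Omega-\sgn\Pi_lu^o_\Omega\|^2$ and $\EE\eta^2$ therefore vanish as $N\to\infty$ and then $l\to\infty$. The truncated functional in (b) is bounded and Lipschitz on $L^2$, so
\[
\iint_\Lambda\min\{h^{-2}|\nabla_{d,h}u|^2,K\}\dd x\dd\mathsf m_0(u)\le\bar D_d+C\sqrt\eps+C'Kh^2
\]
for all $h\le1/4$ and $K\ge1$.

For $K=4/h^2$ the truncation has no effect, and the right side is bounded uniformly in $h$. By Fatou's lemma, $u\in H^1$ for $\mathsf m_0$-almost every $u$, and $u$ is periodic if the window is the torus. Now let $h\to0$ at fixed $K$, then $K\to\infty$, and sum over $d$. Letting $\eps\to0$ gives $\int\|\nabla u\|_2^2\dd\mathsf m_0\le\ee$. Finally, $\mathsf m_0\to\mathsf m$ in total variation as $\ee_0\to\infty$.
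\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:kin}]
Let $f(t)=\min\{t,1\}$. If the theorem fails for some $\eps$, there is a sequence of normalized states with $\rho\to0$, $L^{-2}\le\mu=o(\rho)$ and
\begin{equation}\label{eq:contra}
(\mu N)^{-1}\langle\Psi,(H-E)\Psi\rangle\le\Tr\gamma f(-\Delta/\mu)-\eps .
\end{equation}
Fix a large number $A_0$. Take $\lambda=L$ if $L\sqrt\mu<2A_0$. Otherwise take $\lambda=2^{-j}L$ with $A_0\le\lambda\sqrt\mu<2A_0$. This sequence is admissible. Along a subsequence the same alternative always occurs, $\mu\lambda^2\to K\in[1,4A_0^2]$, and $\ee(\Psi)\to\ee\le K$. The left side of \eqref{eq:contra} tends to $\ee/K$.

Let $\Delta'=\Delta$ if $\lambda=L$. Otherwise let $\Delta'$ be the direct sum of the Neumann Laplacians of the windows. By Proposition~\ref{prop:limit},
\[
\Tr\gamma f(-\Delta'/\mu)\to\int\langle u,f(-\Delta_\Lambda/K)u\rangle\dd\mathsf m\le\frac1K\int\|\nabla u\|_2^2\dd\mathsf m\le\frac\ee K .
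\]
If $\lambda=L$, this contradicts \eqref{eq:contra}.

In the other case, approximate $1-f(t^2)$ uniformly within $\eps/8$ by $\int_0^{s_0}\psi(s)\cos(st)\dd s$, where $s_0$ depends only on $\eps$. Let $S$ be the set of points at distance more than $s_0/\sqrt\mu$ from the faces of the windows. By finite propagation speed, $\cos(s\sqrt{-\Delta/\mu})\1_S=\cos(s\sqrt{-\Delta'/\mu})\1_S$ for $s\le s_0$. Hence
\[
\big|\Tr\gamma\big(f(-\Delta/\mu)-f(-\Delta'/\mu)\big)\big|\le\eps/4+(\Tr\gamma\1_{S^c})^{1/2}\le\eps/4+(6s_0/A_0)^{1/2}+o(1),
\]
where we used that $|u|=1$ in Proposition~\ref{prop:limit}. For large $A_0$ this again contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gamma}]
Part (i) is Proposition~\ref{prop:limit} with $\lambda=L$. For (ii), let $\Theta$ be the positive ground state and $\rho_\Theta$ its density. By (i), $\gamma^{(1)}_\Theta\to\proj1$. Hence $\rho_\Theta(L\,\cdot)/\rho\to1$ in $L^1(\Lambda)$, and this function is uniformly bounded by Lemma~\ref{lem:density}(i). Take $\Psi_N=\Theta\prod_iu(x_i/L)$. Then $\gamma^{(1)}_{\Psi_N}\to\proj u$. Since $|u|=1$ and $\Theta$ is real,
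\[
\ee(\Psi_N)=\int_\Lambda|\nabla u(x)|^2\,\frac{\rho_\Theta(Lx)}\rho\dd x\to\|\nabla u\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BEC}]
Inequality \eqref{eq:BEC} is Theorem~\ref{thm:kin} with $L=N^{1-\kappa}$ and $\mu=\gap L^{-2}$. For the optimality, let $\varphi$ be a real normalized eigenfunction of $-\Delta_\Lambda$ with eigenvalue $\gap$, and apply Theorem~\ref{thm:Gamma}(ii) to $u=e^{is\varphi}$. The excitation energy per particle tends to $\gap s^2$, and $\langle\cN_+\rangle/N$ tends to $1-|\int u|^2=s^2+O(s^4)$. Both claims follow by taking $s$ small.
\end{proof}

\appendix

\section{Local Density Bounds}\label{app:density}

We use the following bounds of Dyson and Lieb--Yngvason \cite[Theorems 2.1 and 3.2]{LY}, valid for nonnegative radial potentials of finite range. With periodic boundary conditions,
\begin{equation}\label{eq:upper}
E_{N,L}\le4\pi\mathfrak a\rho N\big(1+C(\rho\mathfrak a^3)^{1/3}\big)
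\end{equation}
for small $\rho\mathfrak a^3$. With Neumann boundary conditions,
\begin{equation}\label{eq:lower}
E_{N,L}\ge4\pi\mathfrak a\rho N\big(1-C(\rho\mathfrak a^3)^{1/17}\big)
\end{equation}
for small $\rho\mathfrak a^3$ and $L/\mathfrak a\ge C(\rho\mathfrak a^3)^{-6/17}$. The Neumann energy is at most the periodic one, so both bounds hold in both cases. Since $6/17<1/2$, we can apply \eqref{eq:lower} to cubes of side comparable to $\xi$ at densities comparable to $\rho$. We write $E^{\rm Neu}(k)$ for the energy of $k$ particles in such a cube. It is superadditive in $k$. Everything below is stated far enough along an admissible sequence.

\begin{lemma}\label{lem:LY}
If $\langle\Psi,H\Psi\rangle\le E+o(\rho N)$, then \eqref{eq:apriori} holds.
\end{lemma}

\begin{proof}
The kinetic bound follows from \eqref{eq:upper}. For a cell, write $s=k/\nu$. We use \eqref{eq:lower} for $k\le k_0=\lceil6\nu\rceil$, except for very small $s$, where positivity suffices. For $k>k_0$ we use $E^{\rm Neu}(k)\ge kE^{\rm Neu}(k_0)/(2k_0)$. This gives
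\[
E^{\rm Neu}(k)\ge4\pi\mathfrak a\rho\nu\big(s\min\{s,3\}-o(1)(1+s)\big).
\]
Moreover, $s\min\{s,3\}\ge2s-1+\min\{|s-1|,|s-1|^2\}$. We insert this in $H\ge\sum_bE^{\rm Neu}(N_b)$, use $\sum_bN_b=\nu M^3$, and compare with \eqref{eq:upper}.
\end{proof}

Now let the pair potential satisfy $\min\{V,1\}\le\widetilde V\le V$, and add an external potential $v$ with $|v|\le\rho$. Denote by $H^v_k$ and $E^v_k$ the $k$-particle Hamiltonian and its ground state energy, which is the same with or without Bose symmetry. Let $\rho^v$ be the density of the positive ground state of $H_N^v$. Define $\PP$ by \eqref{eq:PP} for $H_N^v$ and any $f_0\ge0$ with $\|f_0\|\le1$. For $g:\Lambda_L\to\mathbb R$ write $g(X)=\sum_ig(x_i)$.

\begin{lemma}\label{lem:density}
The following holds with constants $C,c,c_0>0$ depending only on $V$, and in (iii) also on $K$.
\begin{enumerate}[(i)]
\item We have $\rho^v\le C\rho$. If $|v|\le c_0\rho$, then $\rho^v\ge c\rho$.
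\item Let $g$ be Lipschitz, with $|g|\le c_0$ and $2\xi^2|\nabla g|^2\le|g|$. Then
\[
\big\|e^{g(X)}e^{-T(H_N^v-E_N^v)}\big\|^2\le\begin{cases}\exp(C\rho\int g)&\text{if }g\ge0,\\ \exp(c\rho\int g)&\text{if }g\le0\text{ and }v=0.\end{cases}
\]
The same bounds hold for $\int e^{2g(X(s))}\dd\PP$ when $|s|\le T$.
\item Let $z_1,\dots,z_k$ satisfy $\sum_je^{-\dist(\cdot,z_j)/\xi}\le K\rho\xi^3$. Let $F(\omega_1,\dots,\omega_k;\Gamma)\ge0$ depend on $k$ trajectories and on a family $\Gamma$ of $N-k$ others, all restricted to $[-T,T]$. Then
\[
\int\sum_{i_1,\dots,i_k\text{ distinct}}F(\omega_{i_1},\dots,\omega_{i_k};\text{the others})\dd\PP\le(C\rho)^k\sup_\Gamma\int F\prod_{j=1}^k\mathsf h_{z_j}(\omega_j)\WW(\mathrm d\omega_j),
\]
where $\mathsf h_z(\omega)=\exp\big([\dist(z,\omega(-T))+\dist(z,\omega(T))]/\xi\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a particle in the constant state gives
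\begin{equation}\label{eq:chem}
E^v_{k+1}-E^v_k\le C\rho\qquad(k\le N).
\end{equation}

\noindent\textbf{Step 1: the upper bound in (i).} In this step we allow $|v|\le2\rho$. Let $\Theta$ be the ground state. Divide $\Lambda_L$ into equal cubes of side between $\xi$ and $2\xi$, and let $b$ be one with the largest mean particle number $\bar N$. Let $0\le\chi\le1$ equal one on $b$ and be supported in the cubes touching $b$, with $|\nabla\chi|\le C/\xi$. The eigenvalue equation gives
\[
\langle\chi(x_1)\Theta,(H^v_N-E^v_N)\chi(x_1)\Theta\rangle=\int|\nabla\chi(x_1)|^2\Theta^2 .
\]
Bound the energy of the other $N-1$ particles below by $E^v_{N-1}$, use \eqref{eq:chem}, and sum over the particles. We obtain $\langle\Theta,E^{\rm Neu}(N_b)\Theta\rangle\le C\rho\bar N$. Let $k_0=\lceil K_0\rho\xi^3\rceil$. Superadditivity and \eqref{eq:lower} for $\min\{V,1\}$ give $E^{\rm Neu}(k)\ge cK_0\rho(k-k_0)$. For a large constant $K_0$ it follows that $\bar N\le2k_0$.

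Next, drop the interactions of the first particle in the Feynman--Kac formula for $\Theta=e^{-T(H^v_N-E^v_N)}\Theta$. By \eqref{eq:chem} and Minkowski's inequality, $\sqrt{\rho^v}\le Ce^{T\Delta}\sqrt{\rho^v}$. With \eqref{eq:heat} and $\bar N\le C\rho\xi^3$, this gives $\rho^v\le C\rho$.

\noindent\textbf{Step 2: (ii) for $g\ge0$.} We use Davies' exponential weights \cite{D}. Let $\psi_s=e^{sg(X)/T}e^{-s(H^v_N-E^v_N)}\psi$ for $0\le s\le T$, and let $\tilde g=g/T+|\nabla g|^2$. Then
\begin{equation}\label{eq:davies}
\frac12\frac{\mathrm d}{\mathrm ds}\|\psi_s\|^2\le\langle\psi_s,(\tilde g(X)-H^v_N+E^v_N)\psi_s\rangle\le(E^v_N-E^{v-\tilde g}_N)\|\psi_s\|^2\le\|\psi_s\|^2\int\tilde g\,\rho^{v-\tilde g}.
\end{equation}
The last inequality is the variational principle. For $g\ge0$ we have $0\le\tilde g\le2\rho g\le\rho$, and Step 1 gives the norm bound. The density of $X(s)$ under $\PP$ is the product of $e^{-(3T\pm s)(H^v_N-E^v_N)}f_0$ over the two signs. The bound for $\PP$ thus follows by Cauchy--Schwarz.

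\noindent\textbf{Step 3: (iii).} Let $\beta$ be the supremum on the right side, and let $g_j=e^{-\dist(\cdot,z_j)/\xi}$. Fix $i_1,\dots,i_k$ and drop all interactions of these labels. By \eqref{eq:heat}, their parts outside $[-T,T]$ contribute
\[
p_T(x,\omega(-T))\,p_T(\omega(T),x')\le C\xi^{-6}\,\mathsf h_{z_j}(\omega)\,g_j(x)g_j(x').
\]
The integral over their inner parts is then at most $\beta$. The other labels produce the operator $e^{-4T(H^v_{N-k}-E^v_N)}$, of norm at most $C^k$ by \eqref{eq:chem}. The term is thus at most
\[
\beta C^k\xi^{-6k}\Big\|\int f\prod_jg_j(x_{i_j})\dd x_{i_1}\cdots\mathrm dx_{i_k}\Big\|^2\le\beta C^k\xi^{-3k}\int f^2\prod_jg_j(x_{i_j})\dd X .
\]
The sum of the last product over the labels is at most $\prod_jg_j(X)\le t^{-k}\exp(2t\sum_jg_j(X))$ for any $t>0$. Take $t=c/(K\rho\xi^3)$. Step 2 with $g=t\sum_jg_j$ gives $\int f^2e^{2g(X)}\le C^k$, which proves (iii).

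\noindent\textbf{Step 4: the lower bound in (i).} Tracing out one particle gives $E^v_N\le\frac N{N+1}E^v_{N+1}$. By \eqref{eq:lower}, $E^v_{N+1}-E^v_N\ge E^v_N/N\ge c\rho$ if $c_0$ is small. Fix $x$, and add to the ground state a particle in a normalized bump of radius $K_1\xi$ around $x$. This shows that
\[
c\rho\le C\rho K_1^{-2}+c_0\rho+C(K_1\xi)^{-3}\int_{\dist(\cdot,x)\le2K_1\xi}\rho^v .
\]
For large $K_1$ and small $c_0$, the last integral is at least $c\rho\xi^3$.

Take $f_0=\Theta$, so that $\PP$ is a probability measure and the midpoints have density $\rho^v$. Let $\cA$ be the set of labels with $\dist(\omega_i(\pm T),x)\le K_2\xi$. By (iii) with $k=1$, the mean number of labels outside $\cA$ with $\dist(x_i,x)\le2K_1\xi$ is an arbitrarily small multiple of $\rho\xi^3$ if $K_2$ is large. So $\EE|\cA|\ge c\rho\xi^3$.

For $i\in\cA$, let $\phi_i$ be the mean interaction during $[-T,T]$ between the other trajectories and a bridge through $\omega_i(-T)$, $x$, $\omega_i(T)$. Apply (iii) with $k=2$ and sum over the cube of side comparable to $\xi$ that contains the second midpoint. This gives $\EE\sum_{i\in\cA}\phi_i\le C\rho^2\xi^3T\|V\|_1\le C\rho\xi^3$. Given the other trajectories and $\omega_i(\pm T)$, the density of $x_i$ at $x$ is at least $c\xi^{-3}e^{-\phi_i}$, by \eqref{eq:heat} and Jensen's inequality. A second use of Jensen's inequality gives
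\[
\rho^v(x)\ge c\xi^{-3}\,\EE\sum_{i\in\cA}e^{-\phi_i}\ge c\rho .
\]

\noindent\textbf{Step 5: (ii) for $g\le0$.} Now $-c_0\rho\le\tilde g\le\rho g/2$. Insert Step 4 in \eqref{eq:davies}.
\end{proof}

\section{Discrete Paths in a Tube}\label{app:paths}

Let $U=\{0,\dots,m\}\times\{0,\dots,w-1\}^2$, with $m$ large and $m\le w^2<4m$. Paths take nearest-neighbour steps, distances are in the maximum norm, and $\cX$ is defined as in Section~\ref{sec:chains}.

\begin{lemma}\label{lem:paths}
For small $\eps$ and $R_0\ge10$ there are $\beta,\delta>0$, independent of $m$, and a function
\[
\mathfrak f(B)=\sum_{\emptyset\ne S\subset U}a_S\1(S\subset B),\qquad a_S\ge0,\qquad\sum_Sa_S(2\delta)^{|S|}\le\eps^2,
\]
with the following property. If $\mathfrak f(B)\le\eps$, there is a set $\cY$ of at least $(1-\eps)w^2$ points of the cross-section, and for each $y\in\cY$ a random self-avoiding path in $U\setminus B$ from $(0,y)$ to $(m,y)$, whose first and last steps are longitudinal. For two conditionally independent paths with uniform starting points $y,y'$,
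\begin{equation}\label{eq:EIT}
\EE\big[e^{\beta\cX}\1(y,y'\in\cY)\big]\le3,
\end{equation}
both when $y,y'$ are independent and when $y=y'$. If $q_e$ is the probability that $y\in\cY$ and the path uses $e$, then
\begin{equation}\label{eq:occupation}
\sum_{e\text{ longitudinal}}(q_e-w^{-2})_+^2+\sum_{e\text{ not longitudinal}}q_e^2\le C\eps
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
\textbf{Step 1: paths without obstacles.} Let $\mathcal I$ run over the intervals $[(k-1)2^l,(k+1)2^l]\subset[0,m-1]$ with integers $k$ and $l\ge0$. Let $t_{\mathcal I}$ be the tent function of height one on $\mathcal I$. Take independent variables $z_{\mathcal I}$, uniform on $[-1,1]^2$, and $z$, uniform on $[0,2w]^2$. For $t=0,\dots,m-1$ put
\[
Z(t)=\operatorname{fold}\Big(z+\eps\sum_{\mathcal I}|\mathcal I|^{2/3}t_{\mathcal I}(t)\,z_{\mathcal I}\Big),
\]
where fold replaces each coordinate by its distance to $2w\mathbb Z$. Each $Z(t)$ is uniform on $[0,w]^2$. Moreover $Z(0)=Z(m-1)$ and $|Z(t+1)-Z(t)|\le C\eps\le1$.

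The path $\zeta$ passes from layer $t$ to layer $t+1$ at the transverse position $\lfloor Z(t)\rfloor$, and makes at most two transverse steps in each inner layer. It joins $(0,y)$ to $(m,y)$, where $y=\lfloor Z(0)\rfloor$. It uses each longitudinal edge with probability $w^{-2}$, and each other edge with probability at most $C\eps w^{-2}$.

For two such paths let $\mathsf c=\sum_te^{-|Z(t)-Z'(t)|}$. Condition on $Z'$ and $z$. Let $0=t_0\le t_1<\dots<t_k$ and $r_j=\min\{t_j-t_{j-1},m-1-t_j\}$. If $r_j\ge2$, take $2^l\in(r_j/4,r_j/2]$ and the interval $\mathcal I$ of length $2^{l+1}$ whose centre is nearest to $t_j$. Then $t_{\mathcal I}(t_j)\ge1/2$, and $t_{\mathcal I}$ vanishes up to $t_{j-1}$. Given all variables except $z_{\mathcal I}$, the point $Z(t_j)$ has density at most $C(\eps^{-2}r_j^{-4/3}+w^{-2})$. Integrating successively for $j=k,\dots,1$ gives
\[
\EE\prod_je^{-|Z(t_j)-Z'(t_j)|}\le\prod_jC\big(\eps^{-2}(1+r_j)^{-4/3}+w^{-2}\big).
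\]
Since $m\le w^2$, the sum of the right side over $t_1,\dots,t_k$ is at most $(C\eps^{-2})^k$. Using $e^s\le1+2s$ on $[0,1]$ and expanding the product, we find for $\beta_0=c\eps^2$ that
\begin{equation}\label{eq:base}
\EE e^{2\beta_0\mathsf c}\le2
\end{equation}
for both joint laws of $y,y'$.

\noindent\textbf{Step 2: detours.} An \emph{animal} is a nonempty subset of $U$ that is connected by steps of length at most $2R_0$. Say that an animal $S$ blocks $y$ if $\diam S\ge w-1$, or if $S$ is within distance $\diam S+1$ of $(0,y)$ or $(m,y)$. At most $C_{R_0}^k$ animals of size $k$ block a given $y$. Let $\cY$ be the set of $y$ not blocked by any animal contained in $B$.

We use the following theorem of Kesten, in the version for boxes in \cite[Theorem 4]{T}. Let $S\subset U$ be connected by steps of length one in the maximum norm, and let $S'$ be a nearest-neighbour component of $U\setminus S$. Then the points of $S'$ at distance one from $S$ form a nearest-neighbour connected set.

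Let $y\in\cY$, and let $S$ be a component of $B$ for steps of length one. The complement of its bounding box is connected and contains both endpoints of $\zeta$. Take the first such $S$ that $\zeta$ meets. By the theorem, we can replace the part of $\zeta$ between its first and last visits to $S$ by a path at distance one from $S$. This path avoids $B$ and the two endpoints. Continue with the rest of $\zeta$, and finally erase loops. The resulting path $\tilde\zeta$ has the same first and last edges as $\zeta$.

\noindent\textbf{Step 3: the function $\mathfrak f$.} Let $\mathcal C$ be the set of animals within distance $2R_0$ of both $\zeta$ and $\zeta'$. Let $\Xi$ be the total size of the maximal animals of $B$ that belong to $\mathcal C$. Each detour runs along a component of $B$ that meets the original path. Therefore
\begin{equation}\label{eq:Xi}
\cX(\tilde\zeta,\tilde\zeta')\le C_{R_0}(\mathsf c+\Xi),\qquad\big|(\tilde\zeta\setminus\zeta)\cap(\tilde\zeta'\setminus\zeta')\big|\le C\,\Xi,
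\end{equation}
where paths are viewed as sets of edges.

If an animal of size $k$ in $\mathcal C$ is near $\zeta$ in layer $t$, then $|Z(t)-Z'(t)|\le CR_0k$. For small $\delta$ this gives $\sum_{S\in\mathcal C}(2e\delta)^{|S|}\le C_{R_0}\delta\,\mathsf c$. Let $P(B)$ be the sum of $\prod_Se^{|S|}\1(S\subset B)$ over all nonempty families of disjoint animals in $\mathcal C$. Then $P(B)\ge e^\Xi-1$. If each $\1(S\subset B)$ is replaced by $(2\delta)^{|S|}$, then $P$ becomes at most $\exp(C_{R_0}\delta\,\mathsf c)-1$. Define
\[
\mathfrak f(B)=w^{-2}\sum_y\sum_{S\text{ blocks }y}\1(S\subset B)+\EE_{y,y'\text{ independent}}\big[e^{\beta_0\mathsf c}P(B)\big]+\EE_{y=y'}\big[e^{\beta_0\mathsf c}P(B)\big].
\]
By \eqref{eq:base}, its coefficients satisfy $\sum_Sa_S(2\delta)^{|S|}\le C_{R_0}\delta/\beta_0\le\eps^2$ for small $\delta$.

Suppose that $\mathfrak f(B)\le\eps$. Then $|\cY|\ge(1-\eps)w^2$, $\EE\,\Xi\le\eps$ and $\EE e^{\beta_0\mathsf c+\Xi}\le2+\eps$. The first bound in \eqref{eq:Xi} gives \eqref{eq:EIT}. Finally, $q_e$ is at most the probability that $e\in\zeta$ plus the probability that $y\in\cY$ and $e\in\tilde\zeta\setminus\zeta$. By the second bound in \eqref{eq:Xi}, the squares of the latter probabilities sum to at most $C\eps$. With Step 1 this proves \eqref{eq:occupation}.
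\end{proof}

\end{document}
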